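\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathcal H^1}
\newcommand{\A}{\mathcal A}
\newcommand{\Aper}{\mathcal A_{\rm per}}
\newcommand{\PP}{\mathbf P}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\title{\bf The $\Gamma$-limit of the fully nonlinear 2D smectic energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the rotationally invariant energy of a 2D smectic,
\[
E_\e(\Phi)=\frac12\int\frac1\e\big(1-|\nabla\Phi|\big)^2+\e\Big(\dive\frac{\nabla\Phi}{|\nabla\Phi|}\Big)^2dx,
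\]
on phases $\Phi$ without critical points. On any bounded domain, bounded energy as $\e\to0$ implies compactness of $\nabla\Phi$ in $L^2$, and a wall of half-angle $X$ costs at least $2(\sin X-X\cos X)$ per unit length. For periodic samples we determine the whole $\Gamma$-limit. It equals this wall energy on solutions of the eikonal equation which have finite entropy production and obey the maximum principle, and it is infinite otherwise. The recovery sequence requires no $BV$ hypothesis.
\end{abstract}

\section{Introduction}

A smectic-A liquid crystal is a stack of fluid layers, described by the level sets of a phase $\Phi$. Its energy penalizes changes in the spacing of the layers and their mean curvature \cite{deGP,SK05}. In two dimensions, after normalization, it reads
\begin{equation}\label{energy}
E_\e(\Phi)=\int_\Omega e_\e(\Phi)\,dx,\qquad e_\e(\Phi)=\frac1{2\e}\big(1-|\nabla\Phi|\big)^2+\frac\e2\Big(\dive\frac{\nabla\Phi}{|\nabla\Phi|}\Big)^2,
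\end{equation}
where $\e$ is the penetration depth. For small $\e$ one expects equally spaced layers which bend sharply along walls. The goal of this paper is to derive the resulting theory of walls from \eqref{energy} itself.

Much of the literature replaces \eqref{energy} by a small-slope approximation. With $\Phi=x_2-u$, this is
\begin{equation}\label{small}
\frac12\int_\Omega\frac1\e\Big(\partial_2u-\frac12(\partial_1u)^2\Big)^2+\e(\partial_1^2u)^2\,dx .
\end{equation}
Brener and Marchenko \cite{BM} found exact solutions for \eqref{small}. Santangelo and Kamien explained them by a Bogomol'nyi--Prasad--Sommerfield (BPS) decomposition \cite{SK03}, and found special minima of the full energy in the same way \cite{SK05}. Novack and Yan \cite{NY1} studied \eqref{small} as $\e\to0$. They proved compactness under an additional $L^p$ bound, a lower bound, and a matching upper bound when $\nabla u\in BV\cap L^\infty$. They later treated a 3D version \cite{NY2} and the periodic problem \cite{NY3}.

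A second substitute for \eqref{energy} is the Aviles--Giga functional, in which the Hessian replaces the curvature. Lower bounds and compactness for it were proved in \cite{JK,AG,ADM,DKMO}, and upper bounds for limits with $BV$ gradient in \cite{CDL,Pol}. The limits need not have this regularity \cite{ADM}. De Lellis and Otto \cite{DLO} showed that they still have a rectifiable jump set, and a recent preprint \cite{TWW} shows that their entropy production is concentrated on it. For the micromagnetic model of Rivi\`ere and Serfaty \cite{RS1,RS2}, concentration is due to Marconi \cite{Mar}. As far as we know, the general recovery sequences published for these models all assume $BV$, and no compactness or $\Gamma$-convergence theorem is available for \eqref{energy}.

We work with phases that have no critical points, so that the layers are smooth curves and \eqref{energy} is defined classically. We do not restrict their slope: layers may overhang, fold or spiral. If $\nabla\Phi$ jumps between unit vectors $m^\pm$ across a set $J$, write $|m^+-m^-|=2\sin X$ with $X\in(0,\pi/2]$, and set
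\begin{equation}\label{wall}
E_0(\Phi)=\int_J f(X)\,d\HH,\qquad f(X)=2(\sin X-X\cos X).
\end{equation}
The function $f$ is the energy of the one-dimensional curvature wall of the physics literature \cite{BK}. It also occurs in \cite{RS1}. We prove:
\begin{itemize}
\item compactness of sequences with bounded energy, with no further hypothesis (Theorem \ref{cpt});
\item the lower bound $E_0$ for every limit (Theorem \ref{lbd});
\item for periodic samples, a recovery sequence for \emph{every} limit of finite energy (Theorem \ref{ubd}), and hence full $\Gamma$-convergence (Theorem \ref{gamma}).
\end{itemize}

The energy controls only the derivative of the normal along the layers. Nevertheless it satisfies an exact BPS identity for every entropy, see \eqref{identity}. This leads to the kinetic equation of \cite{RS2}, and the first two results follow by the methods of that paper.

The upper bound is the main result, and it meets two obstacles. The first is the lack of $BV$ regularity. We introduce the length $\ell_\e(x)$ over which $\Phi$ has a characteristic through $x$, up to an error $\e$. Any 1-Lipschitz function can be smoothed at cost $\e/\ell_\e^2$ per unit area, and we show that this cost is negligible where $\ell_\e\gg\e$. The proof builds on Marconi's Lagrangian method \cite{Mar}. The second obstacle is that smoothing creates critical points, which are not admissible. We squeeze the layers into bands that avoid the critical points, discard the bands with the wrong topology, and fill the gaps with new layers of controlled curvature.

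The result shows that one-dimensional walls are optimal at every angle, up to complete folds. This contrasts with micromagnetics, where vortices allow cross-tie walls to beat $f(X)$ for $X>\pi/4$ \cite{ARS}. For small angles $f(X)\sim\frac23X^3$, in agreement with the cost in \cite{NY1}. The limit also retains a global constraint, the maximum principle, which is invisible in \eqref{small}. We do not treat disclinations or dislocations, and we prove the upper bound only with periodic boundary conditions.

Section \ref{sec:prelim} contains the definitions. Compactness and the lower bound are proved in Sections \ref{sec:cpt} and \ref{sec:lbd}. We estimate $\ell_\e$ in Section \ref{sec:char} and construct the recovery sequence in Section \ref{sec:ubd}. Four geometric lemmas are proved in the Appendix.

\section{Preliminaries}\label{sec:prelim}

Set $N(a)=(\cos a,\sin a)$ and $T(a)=(-\sin a,\cos a)$. For a domain $\Omega\subset\R^2$ the admissible class is
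\[
\A(\Omega)=\{\Phi\in C^2(\Omega):\nabla\Phi\ne0\text{ in }\Omega\}.
\]
In the \emph{periodic case} we fix $p\in(0,1]$, integrate over $\Omega=\T^2=\R^2/\Z^2$, and use
\[
\Aper=\{\Phi\in\A(\R^2):\Phi-px_2\text{ is }\Z^2\text{-periodic}\}.
\]
Thus $p<1$ describes a dilated sample. We regard these phases as functions on the cylinder $\mathcal C=(\R/\Z)\times\R$.

A \emph{layer} is a noncontractible embedded closed $C^1$ curve in $\mathcal C$. We identify it with its lift $\gamma:\R\to\R^2$, oriented so that $\gamma(s+1)=\gamma(s)+(1,0)$. The following version of Hopf's theorem on turning tangents is proved in the Appendix.

\begin{lemma}\label{turning}
On each layer there is a canonical continuous function $\theta$ such that $N(\theta)$ is the normal pointing to the upper side. It is invariant under translations and continuous under $C^1$ deformations.

Let $\gamma,\tilde\gamma$ be equal or disjoint layers. Suppose a simple polygonal arc in $\R^2$ joins $P\in\gamma$ to $Q\in\tilde\gamma$, and meets these curves only at $P,Q$, transversally. If $\gamma=\tilde\gamma$, let $P$ precede $Q$. Then $\theta(Q)-\theta(P)$ is the sum of the exterior angles of the path which follows $\gamma$ up to $P$, then the arc, and then $\tilde\gamma$.
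\end{lemma}

For an admissible phase write $\nabla\Phi=\rho N(\theta)$ with $\rho>0$. The angle $\theta$ is a $C^1$ function on each disc in $\Omega$. If $\Phi\in\Aper$, then $\Phi:\mathcal C\to\R$ is a proper submersion, so its level sets are layers. Lemma \ref{turning} then defines $\theta$ on all of $\T^2$.

The curvature is $\kappa=\dive N(\theta)=T(\theta)\cdot\nabla\theta$. For smooth $\varphi:\R\to\R$ with $\varphi,\varphi'$ bounded, define the entropy
\[
\Sigma_\varphi(\theta)=\int_0^\theta\varphi(a)N(a)\,da .
\]
We have $\dive\Sigma_\varphi(\theta)=-\varphi(\theta)\dive T(\theta)$ and $\dive(\rho T(\theta))=0$. Therefore
\begin{equation}\label{identity}
\dive\big[\Sigma_\varphi(\theta)+(1-\rho)\varphi(\theta)T(\theta)\big]=\varphi'(\theta)(1-\rho)\kappa,\qquad |(1-\rho)\kappa|\le e_\e(\Phi).
\end{equation}

Let $D$ be a disc or $\T^2$. We say that a Lipschitz function $\Phi$ has \emph{finite entropy production} in $D$ if $\nabla\Phi=N(\theta)$ for some $\theta\in L^1(D)$, and there is a finite signed measure $\sigma$ on $D\times\R$ with
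\begin{equation}\label{entropy}
\dive\Sigma_\varphi(\theta)=\int_\R\varphi'(a)\,\sigma(\cdot,da)\quad\text{for all such }\varphi .
\end{equation}
By a cutoff argument it suffices to check $\varphi\in C_c^\infty(\R)$. Equivalently,
\begin{equation}\label{kinetic}
N(a)\cdot\nabla_x1_{\{a<\theta(x)\}}+\partial_a\sigma=0 .
\end{equation}
This is the class of \cite{RS2}, with $\theta$ allowed to be unbounded. We write $m=\nabla\Phi$ and $\nu=|\sigma|(\cdot\times\R)$.

Up to a constant, every smooth entropy of the divergence-free unit field $T(\theta)$ is $\Sigma_\varphi$ for a periodic $\varphi$. So all its entropy productions are measures, and the structure theorem of De Lellis and Otto applies.

\begin{theorem}[\cite{DLO}]\label{structure}
There is a countably $1$-rectifiable set $J$ such that $m$ has distinct one-sided $L^1$ traces $m^\pm\in\mathbb S^1$ at $\HH$-a.e.\ point of $J$, and vanishing mean oscillation at $\HH$-a.e.\ point outside $J$.
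\end{theorem}

This gives a meaning to \eqref{wall}. At $\HH$-a.e.\ $x\in J$, in coordinates $(s,n)$ centered at $x$ and tangent and normal to $J$,
\begin{equation}\label{blowup}
\Phi=\Phi(x)\pm s\cos X\pm|n|\sin X+o(|s|+|n|),
\end{equation}
with independent signs.

A continuous function on $\mathcal C$ \emph{obeys the maximum principle} if, for every bounded open $U\subset\mathcal C$, both its maximum and its minimum over $\overline U$ are attained on $\partial U$. Elements of $\Aper$ do so. The limiting class $\A_0$ consists of the Lipschitz functions $\Phi$ such that
\[
\Phi-px_2\text{ is periodic},\quad \Phi\text{ has finite entropy production in }\T^2,\quad \Phi\text{ obeys the maximum principle}.
\]

\section{Compactness}\label{sec:cpt}

\begin{theorem}\label{cpt}
Let $\e_j\to0$ and $\sup_jE_{\e_j}(\Phi_j)<\infty$, where either $\Phi_j\in\A(\Omega)$ for a bounded domain $\Omega$, or $\Phi_j\in\Aper$. Along a subsequence, $\nabla\Phi_j\to\nabla\Phi$ in $L^2(\Omega)$, where $\Phi$ has finite entropy production in every disc $D\Subset\Omega$. In the periodic case $\Phi\in\A_0$, and $\Phi_j\to\Phi$ uniformly after adding constants.
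\end{theorem}

We deduce this from a proposition which will also serve for blow-ups.

\begin{proposition}\label{cptprop}
Let $D$ be a disc or $\T^2$. Suppose $\theta_j\in L^1(D)$, $r_j\to0$ in $L^2(D)$, the measures $\sigma_j$ have bounded mass, and
\[
\dive\big[\Sigma_\varphi(\theta_j)+r_j\varphi(\theta_j)T(\theta_j)\big]=\int\varphi'(a)\,\sigma_j(\cdot,da)\quad\text{for all }\varphi .
\]
After shifting the angles by multiples of $2\pi$, a subsequence of $\theta_j$ converges a.e.\ to some $\theta\in L^1(D)$. The limit satisfies \eqref{entropy} with $\sigma$ a weak$^*$ limit of $\sigma_j$.
\end{proposition}

\begin{proof}
Up to bounded functions, $\Sigma_{\cos}(\theta)=(\theta/2,0)$ and $\Sigma_{\sin}(\theta)=(0,\theta/2)$. Hence $\nabla\theta_j$ is the sum of a bounded sequence of measures and the divergence of a bounded sequence in $L^2$. Each $\psi\in C_c^\infty(D)$ of mean zero equals $\dive Z$ for some $Z\in C_c^\infty(D)$ with $\|Z\|_{W^{1,4}}\le C\|\psi\|_\infty$. Testing with $Z$ shows that $\theta_j$ minus its mean is bounded in $L^1$. After the shift, $\theta_j$ is bounded in $L^1$ and generates a Young measure $(\pi_x)$ on $\R$.

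For $\varphi\in C_c^\infty$ the fields $\Sigma_\varphi(\theta_j)$ are bounded. By Murat's lemma \cite{Mur} their divergences are precompact in $H^{-1}_{\rm loc}$. Put $F(a)=\pi_x((a,\infty))$. The div-curl lemma \cite{Tar}, applied to $\det(\Sigma_\varphi,\Sigma_\psi)$, gives for a.e.\ $x$
\[
\iint\varphi(a)\psi(b)\sin(b-a)\big[F(\max\{a,b\})-F(a)F(b)\big]\,da\,db=0\qquad(\varphi,\psi\in C_c^\infty).
\]
Thus $F(b)(1-F(a))=0$ for a.e.\ $a<b$, so $\pi_x$ is a Dirac mass. This proves convergence in measure, and we can pass to the limit in the equation for $\varphi\in C_c^\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cpt}]
By \eqref{identity} the proposition applies with $r_j=1-\rho_j$ and with $\sigma_j$ the image of $(1-\rho_j)\kappa_j\,dx$ under $x\mapsto(x,\theta_j(x))$. A diagonal argument gives a.e.\ convergence of $N(\theta_j)$ in $\Omega$. Since $\rho_j\to1$ in $L^2$, the gradients converge in $L^2$. We record that
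\begin{equation}\label{numu}
\nu\le\mu\quad\text{in }D,
\end{equation}
where $\mu$ is the weak$^*$ limit of $e_{\e_j}(\Phi_j)\,dx$ along a subsequence.

In the periodic case take $D=\T^2$. Functions that obey the maximum principle and have bounded Dirichlet integral are equicontinuous, by the Courant--Lebesgue lemma. The convergence is therefore uniform, and the maximum principle passes to the limit.
\end{proof}

\section{The Lower Bound}\label{sec:lbd}

\begin{theorem}\label{lbd}
If $\Phi_j$ is as in Theorem \ref{cpt} and $\nabla\Phi_j\to\nabla\Phi$ in $L^2$, then $\liminf_jE_{\e_j}(\Phi_j)\ge E_0(\Phi)$.
\end{theorem}

\begin{proof}
By \eqref{numu} it suffices to show that the density $k$ of $\nu$ with respect to $\HH$ on $J$ is at least $f(X)$. At $\HH$-a.e.\ $x\in J$, the measures $r^{-1}\nu(x+r\,\cdot)$ converge to $k(x)$ times the length measure on the tangent line. Apply Proposition \ref{cptprop} to $\theta(x+r\,\cdot)$ on the unit disc. We obtain a pair $(\theta_\infty,\sigma_\infty)$ such that $|\sigma_\infty|(\cdot\times\R)$ is bounded by this line measure, and $N(\theta_\infty)=m^\pm$ on the two half-discs.

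On either half-disc, the set $\{\theta_\infty>a\}$ does not change as $a$ varies over an interval between consecutive arguments of $m^\pm$. By \eqref{kinetic} its indicator has zero gradient there. So $\theta_\infty$ is a constant $\theta^\pm$ on each half-disc.

Let $\mathbf n$ be the normal. Since $T(\theta^+)\cdot\mathbf n=T(\theta^-)\cdot\mathbf n$,
\[
\big(\Sigma_\varphi(\theta^+)-\Sigma_\varphi(\theta^-)\big)\cdot\mathbf n=\int_{\theta^-}^{\theta^+}\varphi'(a)\big(T(a)-T(\theta^-)\big)\cdot\mathbf n\,da .
\]
This determines the finite measure $\sigma_\infty$. Measure angles from the tangent direction for which $\theta^\pm$ are congruent modulo $2\pi$ to $X$ and $-X$, in some order. Then
\[
k(x)\ge\Big|\int_{\theta^-}^{\theta^+}|\cos a-\cos X|\,da\Big| .
\]
Modulo $2\pi$, the interval of integration contains $[-X,X]$ or $[X,2\pi-X]$. These contribute $f(X)$ and $2\sin X+2(\pi-X)\cos X\ge f(X)$, respectively.
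\end{proof}

\begin{remark}\label{profile}
For $X<\pi/2$ the bound is attained by a BPS profile. Let
\[
\e\cos^2\!\vartheta\;\vartheta'(n)=\cos\vartheta-\cos X,\qquad\vartheta(0)=0,\qquad U_X'=\cos X\tan\vartheta .
\]
Then $\vartheta\to\pm X$ exponentially in $|n|/\e$. The phase $s\cos X+U_X(n)$ has $\rho=\cos X/\cos\vartheta$ and $\e\kappa=1-\rho$. Its energy per unit length is therefore $\int_{-X}^X(\cos\vartheta-\cos X)\,d\vartheta=f(X)$. Normalizing $U_X-|n|\sin X$ to vanish at infinity, we have
\[
0\le U_X-|n|\sin X\le\e\int_0^X\frac{\cos\vartheta\,\cos\frac{X-\vartheta}2}{\sin\frac{X+\vartheta}2}\,d\vartheta\le3\e .
\]
\end{remark}

\section{An Estimate for the Length of Characteristics}\label{sec:char}

Fix $\Phi\in\A_0$, together with $\theta$ and $\sigma$. For $0<\e<1/10$ define
\begin{equation}\label{ell}
\ell_\e(x)=\max\Big\{\ell\le\tfrac1{10}:\ \osc_{B_\ell(x)}\Phi\ge2\ell-\e\Big\}.
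\end{equation}
Since $\Phi$ is 1-Lipschitz, the inequality holds for all $\ell\le\ell_\e(x)$. Clearly $\ell_\e\ge\e/2$.

\begin{theorem}\label{key}
\begin{enumerate}
\item[(i)] $\displaystyle\lim_{\Lambda\to\infty}\sup_\e\int_{\T^2\cap\{\ell_\e>\Lambda\e\}}\frac{\e}{\ell_\e^2}\,dx=0$.
\item[(ii)] For every $\Lambda$ there is $R_\Lambda$ such that, for small $\e$, $\ell_\e(x)\le\Lambda\e$ implies $\nu(B_{R_\Lambda\e}(x))\ge\e/R_\Lambda$.
\item[(iii)] The measure $\nu$ vanishes on $\HH$-null sets.
\end{enumerate}
\end{theorem}

We use a stationary form of the Lagrangian representation in \cite{Mar}. Lemmas \ref{cross} and \ref{stops} adapt Marconi's arguments. We include proofs because our $\theta$ may be unbounded.

By \eqref{kinetic}, the vector measures
\[
\mathbf M^\pm=\big(1_{\{\pm(\theta(x)-a)>0\}}N(a)\,dx\,da,\ \pm\sigma\big)
\]
are divergence free on $\T^2\times\R$. We decompose them as Smirnov does \cite{Smi}. Convolve $\mathbf M^\pm$ and $|\mathbf M^\pm|$ with a Gaussian. The quotient is a smooth field of length at most $1$, and its flow preserves the convolved measure. This gives a measure on 1-Lipschitz curves $\gamma=(x,a):\R\to\T^2\times\R$ which is invariant under shifts of the parameter $\tau$. The map $\gamma\mapsto\gamma(0)$ is proper, so there is a shift-invariant vague limit $\PP^\pm$ as the Gaussian concentrates. Under $\PP^\pm$ the law of $\gamma(0)$ is $|\mathbf M^\pm|$, and
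\[
\iint_0^1Z(\gamma)\cdot\gamma'\,d\tau\,d\PP^\pm=\int Z\cdot d\mathbf M^\pm
\]
for test fields $Z$. Together with $|\gamma'|\le1$, this forces $\gamma'=(d\mathbf M^\pm/d|\mathbf M^\pm|)(\gamma)$ a.e. Thus $|\gamma'|=1$, $x'=|x'|N(a)$, and the law of $\gamma(0)$ is
\begin{equation}\label{laws}
1_{\{\pm(\theta-a)>0\}}\,dx\,da\ \text{ under }|x'(0)|\PP^\pm,\qquad |\sigma|\ \text{ under }|a'(0)|\PP^\pm .
\end{equation}
Where $a'\ne0$, it has the sign of $\pm d\sigma/d|\sigma|$. We call these curves $\pm$\emph{trajectories}, and discard null sets of them when convenient. In particular, for a fixed Borel representative of $\theta$, we have $\pm(\theta(x)-a)>0$ for $|x'|\,d\tau$-a.e.\ $\tau$ on each $\pm$trajectory.

For rational $\alpha$, use the coordinates $t=x\cdot N(\alpha)$ and $y=x\cdot T(\alpha)$. A \emph{piece} is a compact portion of a trajectory, lifted to the plane, on which $\cos(a-\alpha)\ne0$. It projects to a Lipschitz graph $y(t)$ with $y'=\tan(a-\alpha)$.

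\begin{lemma}\label{cross}
After discarding null sets, any two pieces $y^\pm$ of $\pm$trajectories satisfy the following on their common interval.
\begin{enumerate}
\item[(a)] If $\min a^+>\max a^-$, then $y^+-y^-$ does not take both signs.
\item[(b)] If $|a^\pm-\alpha|<\pi/2$, then $y^+-y^-$ does not pass from a negative value to a later positive one.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to treat countably many families. So fix $\alpha$, the lifts, rational intervals of $\tau$ and $t$, bounds on $|a|$ and $|\tan(a-\alpha)|$, and in case (a) a rational number separating the angles. By \eqref{laws}, for a.e.\ $t$ the law of $(y^\pm(t),a^\pm(t))$ has density at most $C1_{\{\pm(\theta-a)>0\}}$, with bounded support. Hence
\[
\iiint\frac1\delta1_{\{|y^+-y^-|<\delta,\ a^+>a^-\}}\,dt\,d\PP^+d\PP^-\le\frac C\delta\iiint_{|y-\bar y|<\delta}|\theta(t,y)-\theta(t,\bar y)|\,dt\,dy\,d\bar y .
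\]
The last integral is over a bounded set, and the right side tends to $0$ with $\delta$. A forbidden crossing keeps the inner integral on the left bounded away from $0$. By Fatou's lemma, almost no pair has one.

Now discard the $+$pieces which cross a non-null set of $-$pieces. Choose a countable set of the remaining graphs which is dense in the uniform norm, and discard the $-$pieces which cross one of these. Crossing is an open condition, so no crossing pair is left.
\end{proof}

\begin{lemma}\label{stops}
For $|a'(0)|\PP^\pm$-a.e.\ trajectory, $x$ is constant near $\tau=0$. Moreover, Theorem \ref{key}(iii) holds.
\end{lemma}

\begin{proof}
Call a maximal nondegenerate interval on which $x$ is constant a \emph{stop}. During a stop $a'=\pm1$ is a function of $a$, so $a$ is monotone. Almost every trajectory has only bounded stops. Indeed, on the set of curves which stop on $[0,\infty)$, the law of $\gamma(\tau)$ is bounded by the finite measure $|\sigma|$, although $|a(\tau)|\to\infty$. The same applies to $(-\infty,0]$.

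Call $\tau$ an \emph{exit time} if $x$ is not constant on any $[\tau,\tau+\delta]$. For a Borel set $Z\subset\T^2$,
\begin{equation}\label{count}
\int\#\{\text{exit times }\tau\in(0,1):x(\tau)\in Z,\ |a(\tau)|<b\}\,d\PP^\pm\le Cb\,\HH(Z).
\end{equation}
To see this, cover $Z$ by small balls $B_i$ of radii $r_i$. Just after an exit time in $B_i$, the curve $x$ travels a length $r_i$ in $2B_i$. By \eqref{laws}, the mean length travelled in $2B_i$ with $|a|<b$ is at most $Cbr_i^2$. Divide by $r_i$, sum, and apply Fatou's lemma as the cover is refined.

Call a trajectory \emph{turning} if $a'(0)\ne0$ and $0$ belongs to no stop. We claim that for a.e.\ turning trajectory, $x(0)$ lies in a fixed countable union of Lipschitz graphs. Consider a turning $\gamma^+$; the other sign is symmetric. Endpoints of stops are countable and can be neglected. By \eqref{laws} we may then assume that there is a $\gamma^-$ with $\gamma^-(0)=\gamma^+(0)=(x_0,a_0)$ and with the opposite sign of $a'(0)$, for which one of two cases holds.

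\emph{Case 1: $\gamma^-$ is turning.} Take $\alpha$ close to $a_0$. If $(a^+)'(0)<0$, then $a^+>a_0>a^-$ just before time $0$. So $y^+(t_1)<q<y^-(t_1)$ for some rational $q$ and rational $t_1<t(x_0)$. Choose a rational $t_2$ slightly larger than $t(x_0)$. Let $Y$ be the supremum of all $+$pieces over $[t_1,t_2]$ with $|a-\alpha|<1$ and $y(t_1)<q$. Lemma \ref{cross}(b) gives $y^+\le Y\le y^-$, so $x_0$ is on the graph of $Y$. If $(a^+)'(0)>0$, then $y^+>y^-$ just after $t(x_0)$, and we use an infimum instead.

\emph{Case 2: $0$ is interior to a stop of $\gamma^-$.} At one end of the stop $a^-<a_0$. Take a short adjacent portion of $\gamma^-$ and a short portion of $\gamma^+$ around $0$. For suitable $\alpha$ both are pieces, and $\min a^+>\max a^-$. They cannot coincide on an interval, since $\theta>a^+$ a.e.\ on one and $\theta<a^-$ a.e.\ on the other. Thus they differ at a rational $t_1$. By Lemma \ref{cross}(a), $x_0$ again lies on an envelope of $+$pieces specified by rational data.

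This proves the claim. By \eqref{count}, a.e.\ trajectory has only countably many exit times on these graphs. By shift invariance, the turning trajectories form a null set, which is the first assertion. Finally, the right end of a stop is an exit time. So \eqref{laws} and \eqref{count} give $\nu(Z)=0$ when $\HH(Z)=0$.
\end{proof}

Call a uniformly bounded family of functions $g_\e\ge0$ on $\T^2$ \emph{thin} if
\[
\omega(\delta)=\sup_\e\frac1\e\int\min\{g_\e,\delta\}^4\,dx
\]
is finite and tends to $0$ with $\delta$. The family $\sqrt\e$ is thin, and so are sums and multiples of thin families. If $g_\e$ is thin, and a bounded family $k_\e\ge0$ satisfies
\begin{equation}\label{weak}
|\{k_\e>\lambda\}|\le\frac C{\lambda^2}\int_{\{g_\e>\lambda/C\}}g_\e^2\qquad(\lambda>0),
\end{equation}
then $k_\e$ is thin. Indeed, multiplying by $\lambda^3$ and integrating gives
\[
\int\min\{k_\e,\delta\}^4\le C\int g_\e^2\min\{g_\e,\delta\}^2\le C\int\min\{g_\e,\sqrt\delta\}^4+C\delta\int g_\e^4 .
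\]

The central estimate is a two-point inequality in the style of Haj\l asz \cite{Haj}.

\begin{proposition}\label{twopoint}
There is a thin family $g_\e\ge\sqrt\e$ such that, for $z,z'$ outside a null set,
\begin{equation}\label{haj}
|z-z'|\big(g_\e(z)+g_\e(z')\big)\le\e\quad\Longrightarrow\quad|m(z)-m(z')|\le g_\e(z)+g_\e(z').
\end{equation}
\end{proposition}

\begin{proof}
Along a trajectory let $H(\tau)=|\int_0^\tau|x'||$ and $V(\tau)=|\int_0^\tau|a'||$. Define its deflection by
\[
\xi(\gamma)=\sup\{V(\tau):H(\tau)V(\tau)^2\le\e\}.
\]
Put $G(\tau)=V^21_{\{HV^2\le\e,\ V\le\delta\}}$. Then $\min\{\xi,\delta\}^3\le3\int G|a'|\,d\tau$. On the other hand $\int G|x'|\,d\tau\le2\e$, since $H$ and $V$ are monotone on each half-line. This last integral vanishes if $x$ is constant on $[-2\delta,2\delta]$. Shift invariance allows us to exchange the times $0$ and $\tau$, so
\begin{equation}\label{defl}
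\int\min\{\xi,\delta\}^3|x'(0)|\,d\PP^\pm\le3\int\Big(\int G|x'|\,d\tau\Big)|a'(0)|\,d\PP^\pm\le6\e\,\omega_0(\delta).
\end{equation}
Here $\omega_0$ is bounded and independent of $\e$, and $\omega_0(0+)=0$ by Lemma \ref{stops}.

Disintegrate $|x'(0)|(\PP^++\PP^-)$ with respect to $\gamma(0)$, whose law is $dx\,da$. Let $\xi(z,a)$ be the essential infimum of $\xi$ given $\gamma(0)=(z,a)$, and set
\[
g^0_\e(z)=\sup\big\{\beta\in[0,1]:|\{a:\xi(z,a)\ge\beta\}|\ge\beta\big\}.
\]
Then $\min\{g^0_\e,\delta\}^4\le\int\min\{\xi,\delta\}^3da$. So $g_\e^0$ is thin by \eqref{defl}.

Suppose $g_\e^0(z),g_\e^0(z')<\beta\le1/100$ and $|z-z'|\le\e/(2\beta)$. We claim that $|\theta(z)-\theta(z')|\le6\beta$. If not, we may choose a rational $\alpha$ with $\theta(z')+3\beta<\alpha<\theta(z)-3\beta$. There is a $+$trajectory starting at $z$ with $a-\alpha\in(2\beta,3\beta)$, and a $-$trajectory starting at $z'$ with $\alpha-a\in(2\beta,3\beta)$, both with $\xi<\beta$. Each travels a length $\e/\beta^2$ in both directions while its angle changes by less than $\beta$. Hence $(y^+-y^-)'\ge2\beta$ for $|t-t(z)|\le\e/(2\beta^2)$. At $t(z)$ we have $|y^+-y^-|<\e/\beta$. This contradicts Lemma \ref{cross}(b).

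Since $|m|=1$, the claim gives \eqref{haj} with $g_\e=600g_\e^0+\sqrt\e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Part (iii) is in Lemma \ref{stops}. For (i), we first construct a smooth vector field along which $\Phi$ grows at almost unit rate.

Call a ball $B$ of radius $s$ \emph{small} if $\int_Bg_\e^2\le\pi(\e/100)^2$. It contains a point $z_B$, outside the null set of Proposition \ref{twopoint}, with $g_\e(z_B)\le\e/(100s)$. If two small balls meet and their radii differ by at most a factor $2$, then \eqref{haj} gives $|m(z_B)-m(z_{B'})|\le\e/s$.

Let $r(x)$ be the largest radius of a small ball centered at $x$. Then $r$ is 1-Lipschitz and $c\e\le r\le\sqrt\e$. Also $(\e/r)^2$ is bounded by a multiple of the maximal function of $g_\e^2$. The weak-type maximal inequality and \eqref{weak} show that $\e/r$ is thin. Halve $B=B_{r(x)}(x)$ repeatedly until its radius is at most $\e/(2g_\e(x))$. Summing the estimates along this chain and using \eqref{haj} once more, we get
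\[
|m(x)-m(z_B)|\le C\big(g_\e(x)+\e/r(x)\big)\quad\text{for a.e. }x .
\]

Take a Whitney partition of unity $\phi_i$ on $\T^2$, subordinate to balls $\frac1{10}B_i$ of bounded overlap, with $B_i=B_{r(x_i)}(x_i)$. Set $b=\sum\phi_i\,m(z_{B_i})$. Then $|\nabla b|\le C\e/r^2$ and $1-b\cdot m=\frac12\sum\phi_i|m(z_{B_i})-m|^2$. With the thin family $k_\e=C(g_\e+\e/r)$, this gives
\[
|b|\le1,\qquad1-b\cdot\nabla\Phi\le k_\e^2,\qquad|\dive b|\le k_\e^2/\e .
\]

Let $Z_t$ be the flow of $b$, and define $t_\e(x)$ by $\int_{-t_\e}^{t_\e}k_\e^2(Z_tx)\,dt=\e$. For a.e.\ $x$, $\Phi$ increases by at least $2t_\e-\e$ along this orbit segment. Hence $\ell_\e\ge\min\{t_\e,1/10\}$. For $|t|\le t_\e(x)$, the Jacobian of $Z_t$ at $x$ is at least $e^{-1}$. If $s/2<t_\e(x)\le s$, at least half of the defining integral comes from times at which $k_\e^2>\e/(4s)$. Integrating over these $x$ and changing variables,
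\[
\frac\e2\,|\{s/2<t_\e\le s\}|\le2es\int_{\{k_\e^2>\e/(4s)\}}k_\e^2 .
\]
Summing over dyadic $s$ gives \eqref{weak} for $\sqrt{\e/t_\e}$ in terms of $k_\e$. Therefore $\sqrt{\e/\ell_\e}$ is thin. Taking $\delta=\Lambda^{-1/2}$ in the definition proves (i).

If (ii) fails, there are $\e_j\to0$ and $x_j$ with $\ell_{\e_j}(x_j)\le\Lambda\e_j$ and $\nu(B_{j\e_j}(x_j))<\e_j/j$. By Proposition \ref{cptprop}, suitable shifts of $\theta(x_j+\e_j\cdot)$ subconverge to a solution of \eqref{kinetic} on $\R^2$ with $\sigma=0$. For a.e.\ $a$, its superlevel set at height $a$ is a union of lines of direction $N(a)$. These sets are nested and nonparallel lines meet, so the limit is constant. The rescaled phases thus converge locally uniformly to an affine function of unit slope. This contradicts $\ell_{\e_j}(x_j)\le\Lambda\e_j$.
\end{proof}

\section{The Upper Bound}\label{sec:ubd}

\begin{theorem}\label{ubd}
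For every $\Phi\in\A_0$ there are smooth $\Phi_\e\in\Aper$ such that, as $\e\to0$,
\[
\Phi_\e\to\Phi\text{ uniformly},\qquad\nabla\Phi_\e\to\nabla\Phi\text{ in }L^2(\T^2),\qquad E_\e(\Phi_\e)\to E_0(\Phi).
\]
\end{theorem}

Together with Theorems \ref{cpt} and \ref{lbd}, this gives the main conclusion.

\begin{theorem}\label{gamma}
Extend $E_\e$ by $+\infty$ outside $\Aper$ and $E_0$ by $+\infty$ outside $\A_0$. Then $E_\e$ $\Gamma$-converges to $E_0$ on $px_2+L^1(\T^2)$. Moreover $\inf E_\e\to\min E_0$. Up to constants and subsequences, almost minimizers converge uniformly and in $H^1$ to minimizers of $E_0$.
\end{theorem}

The minimum is finite, since the chevron $px_2+\sqrt{1-p^2}\,\dist(x_1,\Z)$ belongs to $\A_0$.

We begin with a smoothing procedure which uses only that $\Phi$ is 1-Lipschitz. From now on $C$ denotes universal constants, and all constructions are periodic.

\begin{proposition}\label{whitney}
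There is a smooth $u$, with $u-\Phi$ periodic, such that
\[
|u-\Phi|\le C\e,\qquad\big||\nabla u|-1\big|\le\frac{C\e}{\ell_\e},\qquad|\nabla^2u|\le\frac C{\ell_\e},\qquad|\nabla^3u|\le\frac C{\e^2}.
\]
\end{proposition}

\begin{proof}
Given $x$, let $\ell\in\{\e/2,\e,2\e,\dots\}$ satisfy $\ell\le\ell_\e(x)<2\ell$. There is a unit vector $\mathbf e$ such that $P(z)=\Phi(x)+\mathbf e\cdot(z-x)$ satisfies
\begin{equation}\label{box}
|\Phi-P|\le C\e\quad\text{on }Q=\{|\mathbf e\cdot(z-x)|\le\ell/2,\ |\mathbf e^\perp\cdot(z-x)|\le\sqrt{\e\ell}\}.
\end{equation}
This is trivial if $\ell\le4\e$. Otherwise choose $x^\pm\in\overline B_\ell(x)$ with $\Phi(x^+)-\Phi(x^-)\ge2\ell-\e$, and let $\mathbf e$ point from $x^-$ to $x^+$. On $Q$ we have $|z-x^\pm|\le|\mathbf e\cdot(z-x^\pm)|+C\e$. So \eqref{box} follows from
\[
\Phi(x^+)-|z-x^+|\le\Phi(z)\le\Phi(x^-)+|z-x^-| .
\]

Suppose two such boxes have lengths $\ell'\le\ell$, and $z\in\frac12Q\cap\frac12Q'$. With $s=\ell'/4$ we get $\Phi(z+s\mathbf e)-\Phi(z-s\mathbf e')\ge2s-C\e$. Hence $|\mathbf e+\mathbf e'|\ge2-C\e/s$, that is,
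\begin{equation}\label{coherent}
|\mathbf e-\mathbf e'|\le C\sqrt{\e/\ell'} .
\end{equation}
For each length choose a maximal family of boxes with $cQ_i$ disjoint, where $c$ is a small universal constant. By \eqref{coherent}, the boxes $\frac14Q_i$ cover all points assigned that length, and the boxes $\frac12Q_i$ of that length have bounded overlap.

Order all chosen boxes by decreasing length. Let $\psi_i$ be a standard cutoff equal to $1$ on $\frac13Q_i$ and supported in $\frac12Q_i$. Put
\[
\phi_i=\psi_i\prod_{j<i}(1-\psi_j),\qquad u=\sum_i\phi_iP_i .
\]
Then $\sum\phi_i=1$. Fix $x$, with its length $\ell$, and a chosen box of that length with $x\in\frac14Q$. Let $P,\mathbf e$ belong to this box. Near $x$ only boxes with $\ell_i\ge\ell$ contribute. For these, at $x$,
\begin{gather*}
|P_i-P|\le C\e,\qquad|\mathbf e_i-\mathbf e|\le C\sqrt{\e/\ell},\qquad|(\mathbf e_i-\mathbf e)\cdot\mathbf e|\le C\e/\ell,\\
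|\nabla^k\psi_i|\le C(\e\ell_i)^{-k/2},\qquad|\partial_{\mathbf e}\psi_i|\le C(\ell\ell_i)^{-1/2}.
\end{gather*}
The last two bounds sum geometrically over the lengths. The partial derivatives of the map $(\psi_i)\mapsto(\phi_i)$ of order at most three are bounded in $\ell^1$, by telescoping. Therefore $\sum|\nabla^k\phi_i|\le C(\e\ell)^{-k/2}$ for $k\le3$, and $\sum|\partial_{\mathbf e}\phi_i|\le C/\ell$. Differentiating $u-P=\sum\phi_i(P_i-P)$ gives
\[
|\nabla u-\mathbf e|\le C\sqrt{\e/\ell},\qquad|\partial_{\mathbf e}u-1|\le C\e/\ell,\qquad|\nabla^ku|\le C\e(\e\ell)^{-k/2}\quad(k=2,3),
\]
and the proposition follows.
\end{proof}

To remove critical points we need three lemmas, which are proved in the Appendix. For small $\e$ choose $h\in[\e,2\e]$ with $p/h\in\mathbb N$, and put $t_k=(k+\frac12)h$. The first lemma is an elementary case of Donaldson's quantitative transversality \cite{Don}.

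\begin{lemma}\label{sard}
For $C_1,\delta_1>0$ there is $\eta\in(0,1/4)$ with the following property. Let $y_i$ be $\e$-separated points, and suppose $\e^{k-1}|\nabla^kv|\le C_1$ on each $B_{3\e}(y_i)$ for $k=1,2,3$. Then one can add to $v$ a smooth $\phi$, supported in these balls and with $\e^{k-1}|\nabla^k\phi|\le\delta_1$ for $0\le k\le3$, so that afterwards
\[
h^{-1}\dist(v,\{t_k\})+|\nabla v|\ge2\eta\quad\text{on each }B_{2\e}(y_i).
\]
\end{lemma}

A \emph{stack} is a set $S=\bigcup_{k\in\Z}S_k\subset\mathcal C$, where the $S_k$ are disjoint closed annuli smoothly fibered by layers, $S_k$ lies below $S_{k+1}$, and $S_{k+p/h}=S_k+(0,1)$. The annuli between them are its \emph{gaps}. Lemma \ref{turning} defines a periodic angle $\theta$ on $S$.

\begin{lemma}\label{extend}
Let $\lambda>0$ be periodic and 1-Lipschitz. Suppose that the normal $\mathbf N$ of a stack satisfies
\begin{equation}\label{normal}
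|\mathbf N(P)-\mathbf N(Q)|\le\frac{|P-Q|}{100\lambda(P)}\quad\text{for }P,Q\in S,\ |P-Q|\le10\lambda(P).
\end{equation}
Then $\theta$ has a Lipschitz extension to $\T^2$ with $|\nabla\theta|\le C/\lambda$.
\end{lemma}

\begin{lemma}\label{close}
Let $S$ be a stack with $|\T^2\setminus S|\le C_1\e$, and let $\theta$ be an extension of its angle with $|\nabla\theta|\le C_1/\e$. Let $\Psi$ be continuous and constant on each gap. Suppose that on $S_k$ it is a smooth submersion onto $[kh,(k+1)h]$, constant on layers, and that $\Psi-px_2$ is periodic. Then for small $\e$ there is a smooth $\Phi_\e\in\Aper$ with $|\Phi_\e-\Psi|\le\e$ and
\[
E_\e(\Phi_\e)\le\int_{\T^2}\tilde e\,dx+C(C_1)\e,\qquad\tilde e=\frac1{2\e}(1-|\nabla\Psi|)^2+\frac\e2(\dive N(\theta))^2 .
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{ubd}]
Fix $\delta\in(0,1)$. We choose a number $\Lambda$, a compact set $K\subset J$, and large numbers $R,A,L$, in this order, and then let $\e\to0$. The positive constants $C_*,c_*$ may depend on $\delta,\Lambda,K,R$, but not on $A,L,\e$. It is important that the constants away from $K$ remain universal.

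\medskip\noindent\emph{Step 1: blocks along the walls.} Let $u$ be given by Proposition \ref{whitney}. By Theorem \ref{key}(i) we can fix $\Lambda$ so that
\begin{equation}\label{bulk}
|\nabla u|\ge\tfrac12\ \text{ on }\{\ell_\e>\Lambda\e\},\qquad\int_{\{\ell_\e>\Lambda\e\}}e_\e(u)\le\delta .
\end{equation}
By Theorem \ref{key}(iii) and the theorems of Lusin and Egorov, there is a compact $K\subset J$ with
\begin{equation}\label{K}
R_\Lambda^3\,\nu(J\setminus K)\le\delta,
\end{equation}
on which $X$ is continuous and \eqref{blowup} holds uniformly. We may take $K$ to be a finite disjoint union of compact subsets of $C^1$ arcs, tangent to $J$ along $K$, such that on each subset either $X\equiv\pi/2$ or $X<\pi/2$.

On each of these subsets let $x_1$ be the first point, and let $x_{j+1}$ be the first point at least $(L+1)\e$ further along the arc than $x_j$. In the coordinates at $x_j$, define the \emph{block}
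\[
Q_j=\{0\le s\le L\e,\ |n|\le2R\e\}.
\]
Its \emph{ends} are the parts where $s\le2\e$ or $s\ge(L-2)\e$. For small $\e$ the blocks are disjoint, and $K$ lies within $2\e$ of their union $\mathcal Q$. There are at most $(\HH(K)+1)/(L\e)$ blocks. With $X_j=X(x_j)$,
\begin{equation}\label{riemann}
\limsup_{\e\to0}\sum_jL\e f(X_j)\le\int_Kf(X)\,d\HH\le E_0(\Phi).
\end{equation}

\noindent\emph{Step 2: profiles.} If $X_j<\pi/2$, let $u_j=\Phi(x_j)\pm s\cos X_j\pm U_{X_j}(n)$, with the signs of \eqref{blowup} and the profile of Remark \ref{profile}.

If $X_j=\pi/2$, we call $Q_j$ a \emph{fold} and let $u_j=b_j\pm U(n)$. Here $b_j\in h\Z$ is nearest to $\Phi(x_j)$, and $U$ is a fixed smooth profile rescaled by $\e$, with $U=|n|-\e$ for $|n|\ge\e$ and $|U|\le\e/8$ otherwise. The \emph{core} of the fold is $\{2\e\le s\le(L-2)\e,\ |n|\le\e\}$.

Set $v=u$ outside $\mathcal Q$ and $v=u+\zeta_j(u_j-u)$ on $Q_j$. Here $\zeta_j$ is a standard product cutoff, supported in $Q_j$ and equal to $1$ for $\e\le s\le(L-1)\e$, $|n|\le R\e$. For small $\e$ we have $|v-\Phi|\le C\e$.

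Take $R\ge2\Lambda+2$. By \eqref{blowup}, $\ell_\e\ge R\e/2$ within distance $R\e/2$ of the side strips $R\e\le|n|\le2R\e$. Thus $|\nabla^2u|\le C/(R\e)$ and $|\nabla u|=1+O(1/R)$ there. Since $u$ is within $C\e$ of an affine function with gradient $m^\pm$, interpolation gives $|\nabla u-m^\pm|\le CR^{-1/2}$ on the strips. For large $R$ the same bounds hold for $u_j$. Away from the ends, it follows that $|\nabla v|=1+O(1/R)$ and $e_\e(v)\le C/(R^2\e)$ on the strips. They therefore cost at most $C(\HH(K)+1)/R$ in total. We fix $R\ge(\HH(K)+1)/\delta$.

Let $\mathcal B$ be the union of the ends and of $\{\ell_\e\le\Lambda\e\}\setminus\mathcal Q$. Outside $\mathcal B$ and the cores, $|\nabla v|\ge1/2$ off $\mathcal Q$ and $|\nabla v|\ge c_*$ on $\mathcal Q$. Moreover
\begin{equation}\label{mainenergy}
\int_{\T^2\setminus(\mathcal B\cup\text{cores})}e_\e(v)\le\sum_{X_j<\pi/2}L\e f(X_j)+C\delta .
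\end{equation}

\noindent\emph{Step 3: the size of $\mathcal B$.} Let $\{y_i\}$ be a maximal $\e$-separated subset of $\mathcal B$. If it is empty, $v$ itself is the required competitor, so assume it is not. Call $y_i$ \emph{far} if $\dist(y_i,\mathcal Q)>A\e$, and \emph{near} otherwise. Let $n_0$ and $n_1$ be the numbers of far and near points. We claim that
\begin{equation}\label{numbers}
\limsup_{\e\to0}\e n_0\le C\delta,\qquad\limsup_{\e\to0}\e n_1\le C_*A^2/L .
\end{equation}
By \eqref{blowup}, a point of $\mathcal B$ within $A\e$ of $Q_j$ has $|n|\le3R\e$ and $s\notin(2\e,(L-2)\e)$. This gives the second bound.

For the first, take $A>R_\Lambda+2$. The balls $B_{R_\Lambda\e}(y_i)$ around far points miss $K$ and overlap at most $CR_\Lambda^2$ times. Each has $\nu$-measure at least $\e/R_\Lambda$, by Theorem \ref{key}(ii). A fixed point of vanishing mean oscillation lies in none of them for small $\e$, because every blow-up of $\Phi$ there is affine with unit slope. By Theorems \ref{structure} and \ref{key}(iii), the upper limit of the $\nu$-measure of their union is at most $\nu(J\setminus K)$. Now use \eqref{K}.

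Apply Lemma \ref{sard} at the far points, which gives a universal $\eta_0$. Apply it again, with a much smaller perturbation, at the near points, which gives $\eta_1\ge c_*$. After halving $\eta_0$, both conclusions hold. We keep the name $v$. The perturbations can be taken so small that the gradient bounds of Step 2 lose at most a factor $2$, and $|v-b_j|\le h/4$ on the cores. Fix a universal $D\ge1$ with $|v-\Phi|\le D\e$.

\medskip\noindent\emph{Step 4: squeezing the layers into bands.} Let $\psi$ be smooth and nondecreasing, with $\psi(t)=t$ near $0$ and $\psi=1$ on $[1/10,\infty)$. For $M_0\ge3$ put
\[
\chi_0(x)=\psi\Big(\sum_{y_i\text{ far}}\exp\Big(-\sqrt{1+|x-y_i|^2/(M_0\e)^2}\Big)\Big),
\]
where the sum includes periodic copies. Define $\chi_1$ in the same way from the near points and a constant $M_1\ge3$. For $l=0,1$, the function $\chi_l$ equals $1$ on the corresponding balls $B_{3\e}(y_i)$, and
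\begin{equation}\label{chi}
|\nabla^k\chi_l|\le\frac{C\chi_l}{(M_l\e)^k}\quad(k=1,2),\qquad\int\chi_l\le CM_l^2\e^2n_l .
\end{equation}
Within $10\e$ of $\mathcal Q$ we also have $\chi_0\le CM_0^2e^{-A/(2M_0)}$. Set
\[
w=\big(1-(1-\eta_0)\chi_0\big)\big(1-(1-\eta_1)\chi_1\big),\qquad\chi=1-w .
\]
Then $0<w<1$, $\chi$ is comparable to $\chi_0+\chi_1$, and $|\nabla^kw|\le C\chi/\e^k$ for $k=1,2$.

The $k$-th \emph{band} is the part of $\{|v-t_k|\le wh/2\}$ outside the cores. The bands are disjoint. They miss the boundary of each core, since there either $v=b_j$, or $w\le1/4$ and $|v-b_j|\le h/4$.

At band points in $B_{2\e}(y_i)$ we have $w\le\eta_l$, and hence $|\nabla v|\ge\eta_l$, where $l=0$ or $1$ according to the type of $y_i$. Choose $M_0$ large and universal, then $M_1\le C_*$ large, then $A$ large. We obtain
\begin{equation}\label{slow}
h|\nabla w|\le\tfrac1{10}|\nabla v|,\qquad\nabla v\ne0
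\end{equation}
on the bands, and also everywhere outside the cores and the balls $B_{2\e}(y_i)$. Indeed, $h|\nabla w|$ is at most $C/M_1$ on far balls, $C\eta_1/M_0$ on near balls, and $C/M_1+C\chi_0/M_0$ everywhere.

On the $k$-th band define
\[
\Psi=t_k+\frac{v-t_k}w,\qquad\text{so that}\qquad\nabla\Psi=\frac{\nabla v-(\Psi-t_k)\nabla w}w\ne0 .
\]
Each component of the band is an annulus fibered by closed level curves of $\Psi$, and it is mapped onto $[kh,(k+1)h]$.

\medskip\noindent\emph{Step 5: selecting a stack.} The regular level set $\{v=t_k\}$ separates the two ends of $\mathcal C$, so it has a noncontractible component. Take the lowest one, and let $S_k$ be the component of the band containing it. Just below this curve $v<t_k$, so $\Psi$ increases upward across $S_k$. Some noncontractible component of $\{v=t_k\}$ separates $S_{k+1}$ from the lower end. Thus $S_k$ lies below $S_{k+1}$, and $S=\bigcup S_k$ is a stack.

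Discard all other components, and extend $\Psi$ continuously by constants on the gaps. On $S$ we have
\begin{equation}\label{unif}
|\Psi-\Phi|\le C\e ,
\end{equation}
and the maximum principle for $\Phi$ extends this to the gaps.

We claim that little has been discarded. Let $x$ be in the $k$-th band. Suppose the gradient line of $v$ through $x$ reaches both values $t_k\pm3D\e$ without meeting a core or a ball $B_{3\e}(y_i)$. By \eqref{slow}, it crosses $\{v=t_k\}$ inside the band component of $x$. Its upper endpoint lies in $\{\Phi>t_k+D\e\}\subset\{v>t_k\}$. By the maximum principle, every component of the former set reaches the upper end of $\mathcal C$. Likewise the lower endpoint is joined to the lower end within $\{v<t_k\}$. The level curve crossed is therefore noncontractible and lowest, so $x\in S_k$.

Such gradient lines have length at most $C_*\e$, and at most $C\e$ if they stay where $|\nabla v|\ge1/4$. Let $\mathcal E$ be the union of balls of radius $C\e$ around the far points and of radius $C_*\e$ around the near points. For $A$ large, every discarded point lies in $\mathcal E$ or within $C\e$ of a core.

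The loss next to a core would change the leading constant, so we repair it. Consider the middle of a fold, at distance $C_*\e$ from the ends and thus outside $\mathcal E$. The bands in $\e<|n|<R\e$ are nearly straight strips, with consecutive indices on either side. Only $S_k$ and $S_{k+1}$ border the gap between them. So on each side the retained strips are consecutive, and the two innermost ones belong to the same $S_k$. Hence there is $d_j\in[\e,C\e]$ such that exactly the strips in $|n|>d_j$ are retained, and $v\in h\Z$ on $|n|=d_j$.

Push $v,w,S,\Psi$ forward by a diffeomorphism of $Q_j$ which changes only $n$, and is the identity near the ends and for $|n|\ge R\e$. In the middle we take it independent of $s$, with these properties:
\begin{itemize}
\item it maps $|n|\le d_j$ onto $|n|\le\e$;
\item it is a translation on each half of $d_j\le|n|\le R\e/2$;
\item its derivative is $1+O(1/R)$ for $R\e/2\le|n|\le R\e$.
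\end{itemize}
This adds $C/R$ per unit length to the energy of $v$, and changes the other bounds on $Q_j$ by factors $C_*$. Enlarge $\mathcal E$, keeping its form, to contain the parts of the folds outside their middles. Then \eqref{mainenergy} holds with $\mathcal E$ in place of $\mathcal B$. The middle of each core lies in a gap, and
\begin{equation}\label{Sform}
S=\{\dist(v,\{t_k\})\le wh/2\}\quad\text{outside $\mathcal E$ and the cores.}
\end{equation}

\noindent\emph{Step 6: the angle.} Let $\mathcal N=\mathcal Q\cup\{\chi_1\ge1/2\}$. We write $C(x)$ for a bound which is $C_*$ within $10\e$ of $\mathcal N$ and universal elsewhere. Outside $\mathcal N$ we have $w\ge\eta_0/2$, and all bounds on $v$ are universal.

The normal of $S$ is the direction of $\nabla v-\beta\nabla w$, where $\beta=\Psi-t_k$ on $S_k$. For $P,Q\in S$ with $|P-Q|\le\e$, we claim that
\[
|\mathbf N(P)-\mathbf N(Q)|\le C(P)|P-Q|/\e .
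\]
If $P,Q$ lie in the same $S_k$, this follows from $\beta=(v-t_k)/w$ and \eqref{slow}. Otherwise $|v(P)-v(Q)|\ge\chi(P)h/2$. The only additional term is then $|\beta(P)-\beta(Q)||\nabla w(P)|\le C(P)\chi(P)\le C(P)|P-Q|/\e$.

So \eqref{normal} holds with $\lambda=\min\{c\e,\ c_*\e+(\dist(\cdot,\mathcal N)-\e)_+\}$, where $c$ is universal. Lemma \ref{extend} extends the angle $\theta$ of $S$ with $|\nabla\theta|\le C(x)/\e$.

Next we optimize $\theta$ in the middle of each core. A segment across the core meets $\partial S$ almost orthogonally, at two points with almost opposite normals. By Lemma \ref{turning}, the angles there differ by approximately $\pm\pi$, and not by a larger odd multiple of $\pi$. They are thus $\theta_j\pm\pi/2+O(C_*\chi)$ in some order, where $\theta_j$ is a constant with $N(\theta_j)$ parallel to the wall.

Fix a smooth $\vartheta$ on $[-1,1]$ with $\vartheta(\pm1)=\pm\pi/2$ and $\int_{-1}^1((\sin\vartheta)')^2\le2+2\delta$. With the appropriate sign, $\theta_j\pm\vartheta(n/\e)$ differs from $\theta$ in the middle of the core by at most $C_*\dist(\cdot,S)/\e$. This is because the adjacent parts of $\partial S$ are the Lipschitz graphs $|n|=\e+\chi h/2$. The difference, extended by $0$ to $S$ and to the complement of $Q_j$, is therefore $C_*/\e$-Lipschitz. Add a Lipschitz extension of it to $\theta$. Now $\theta=\theta_j\pm\vartheta(n/\e)$ in the middle of the core, and still $|\nabla\theta|\le C(x)/\e$. Since $\nabla\Psi=0$ there, the integral of $\tilde e$ across the core is at most
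\[
1+(1+\delta)\le(1+\delta)f(\pi/2).
\]

\noindent\emph{Step 7: the energy.} Everywhere $\tilde e\le C(x)/\e$. On $S\setminus\mathcal E$,
\[
\tilde e\le e_\e(v)+C(x)\chi/\e .
\]
Indeed, $|\nabla\Psi-\nabla v|\le C(x)\chi$, and each layer is a level curve of $v-\beta w$ for a constant $|\beta|\le h/2$.

Outside $\mathcal E$ and the cores, the gaps form the set $\{\dist(v,h\Z)<\chi h/2\}$, by \eqref{Sform}. There $|\nabla v|\ge1/C(x)$ and $|\nabla^2v|\le C(x)/\e$, and $\chi$ varies by at most a factor $C(x)$ on balls of radius $\e$. So these gaps occupy a fraction at most $C(x)\chi$ of each such ball. Finally, $\chi_1\ge c_*$ within $10\e$ of $\{\chi_1\ge1/2\}$.

By \eqref{numbers} and \eqref{chi}, all these errors, including the contribution of $\mathcal E$, have upper limit at most
\[
\limsup_{\e\to0}\Big(C\e n_0+C_*\e n_1+\frac{C_*}\e\int_{\{\dist(\cdot,\mathcal Q)\le10\e\}}\chi_0\Big)\le C\delta+\frac{C_*A^2}L+C_*e^{-A/(2M_0)} .
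\]
Choose $A$ and then $L$ so that the last two terms are below $\delta$. With \eqref{riemann}, \eqref{mainenergy} and Step 6, we obtain
\[
\limsup_{\e\to0}\int\tilde e\le(1+\delta)E_0(\Phi)+C\delta .
\]

The same estimates show that the gaps have area $O(\e)$. Lemma \ref{close} therefore gives $\Phi_\e\in\Aper$ with the same energy bound, and $\Phi_\e\to\Phi$ uniformly by \eqref{unif}. Note that $E_0(\Phi)\le\nu(\T^2)<\infty$ by the proof of Theorem \ref{lbd}. A diagonal argument in $\delta$, together with Theorems \ref{cpt} and \ref{lbd}, completes the proof.
\end{proof}

\begin{remark}
The maximum principle cannot be dropped from the definition of $\A_0$. If $p<1$, a zigzag function of $x_2$ with slopes $\pm1$ and mean slope $p$ has finite entropy production and finite wall energy. By Theorem \ref{cpt}, it is not the limit of any admissible sequence with bounded energy.
\end{remark}

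\section{Appendix}

\begin{proof}[Proof of Lemma \ref{turning}]
Let $\beta:\R\to\R^2$ be a simple, piecewise regular $C^1$ curve without cusps, such that $\beta(s)-(s,0)$ is bounded. On $\{s<t\}$ the secant $\beta(t)-\beta(s)$ has a unique continuous argument $\alpha(s,t)$ which lies in $(-\pi/2,\pi/2)$ when $t-s$ is large. Its limit on the diagonal is an argument of the tangent. This limit is continuous away from corners, and jumps at each corner by the exterior angle.

For a layer, set $\theta=\alpha(s,s)+\pi/2$. By uniqueness this is periodic, invariant under translations, and continuous under $C^1$ deformations. Now let $\beta$ be the path in the statement. By uniqueness again, its tangent angle agrees with that of $\gamma$ far to the left, and with that of $\tilde\gamma$ far to the right. By continuity they agree up to $P$ and from $Q$ on. The formula follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{sard}]
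Rescale so that $\e=1$, and consider first a single ball. By Sard's theorem, for each $\delta'>0$ there is a constant $|c|\le\delta'$ such that all the $t_k$ are regular values of $v+c$. Then $h^{-1}\dist(v+c,\{t_k\})+|\nabla v|$ has a positive minimum on $\overline B_2$. Modulo constants in $h\Z$, the admissible $v$ are precompact in $C^2$, and Sard's theorem holds for $C^2$ functions of two variables. Hence $c$ can be chosen so that this minimum is at least some $\eta(\delta',C_1)>0$.

Divide the points into a bounded number of classes, in each of which the balls $B_3(y_i)$ are disjoint. Treat the classes in turn, adding on each ball such a constant times a cutoff equal to $1$ on $B_2(y_i)$. At each stage take $\delta'$ much smaller than $\delta_1$ and than all the previous values of $\eta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{extend}]
We work in the plane. First let $P,Q\in S$ with $|P-Q|\le\lambda(P)$. By \eqref{normal}, the layer through $Q$ is locally a graph over the tangent line at $P$. It meets the normal line through $P$ at a point $Q'$ with $|Q'-P|\le2|P-Q|$. Follow this layer from $Q$ to $Q'$, and then the segment to $P$. At all points of $S$ on the way, $|\mathbf N-\mathbf N(P)|\le1/10$. Across each gap on the segment the two exterior angles are close to $\pi/2$ and $-\pi/2$, so $\theta$ changes by less than $1$. Thus $\theta$ stays on one branch of the argument, and
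\begin{equation}\label{local}
|\theta(P)-\theta(Q)|\le|P-Q|/\lambda(P).
\end{equation}

Let $d$ be the length metric of $|dx|/\lambda$. If $|P-Q|>\lambda(P)$, then $d(P,Q)\ge c$. We can join $P$ to $Q$ by a simple polygonal arc, transversal to $\partial S$, which has at most $Cd(P,Q)$ sides, each shorter than the minimum of $\lambda$ on it. Between the first and the last point of $S$ on a side, $\theta$ changes by at most $1$, by \eqref{local}. Across a part of the arc which lies in a gap and contains $k\ge1$ vertices, it changes by at most $(k+2)\pi$, by Lemma \ref{turning}. Hence $|\theta(P)-\theta(Q)|\le Cd(P,Q)$ for all $P,Q\in S$. The function $\inf_{P\in S}(\theta(P)+Cd(P,\cdot))$ is the required periodic extension.
\end{proof}

\begin{proof}[Proof of Lemma \ref{close}]
Constants here depend on $C_1$. Narrow the annuli $S_k$ by an arbitrarily small amount, reparametrize $\Psi$ accordingly, and mollify $\theta$ away from the narrowed annuli. This changes $\Psi$ and $\int\tilde e$ arbitrarily little. So we may assume that $\theta$ is smooth, and that the orbits of $T(\theta)$ are closed near $S$. In the gaps they may spiral, and we must close them.

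Let $G$ be a gap, and let $I$ be a shortest segment joining its two boundary curves. Denote its length by $d$. Every vertical line meets $G$ in length at least $d$. Summing over one period,
\begin{equation}\label{sumd}
\sum_Gd\le C\e .
\end{equation}
The segment $I$ is orthogonal to both curves, so $\theta$ has the same value $\theta_I$ at both ends, by Lemma \ref{turning}. Use coordinates in which $I=\{s=0,\ 0\le n\le d\}$, and put $l=c\sqrt{d\e}$ with $c$ small. Then $d\le Cl$. For $|s|\le2l$, the boundary curves through the ends of $I$ are graphs within $d/4$ of $n=0$ and $n=d$. On them $|\theta-\theta_I|<1/8$.

The region $G'$ between these graphs lies in $G$. Indeed, another boundary arc entering $G'$ within $\e/C$ of an end of $I$ would be an almost parallel graph, and would cross $I$. A boundary point elsewhere in $G'$ would be closer than $d$ to both ends of $I$, if $c$ is small. Both are impossible.

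In $G'$ we have $|\theta-\theta_I|\le Cl/\e$. By a smooth truncation of $\theta-\theta_I$, cut off in $l\le|s|\le2l$, we arrange that $|\theta-\theta_I|\le1/4$ in $G'\cap\{|s|\le l\}$. This leaves $\theta$ unchanged near $\partial G'$, and keeps $|\nabla\theta|\le C/\e$. The orbits there are graphs $n=Y(s,n_0)$ with
\[
Y(0,n_0)=n_0,\qquad|\partial_sY|\le Cl/\e,\qquad|\partial_s^2Y|\le C/\e .
\]

Cut $G$ along $I$. The result is a disc on which $T(\theta)$ has no zeros. By the Poincar\'e--Bendixson theorem, every orbit runs from one copy of $I$ to the other. The return map $\Pi:I\to I$, in the direction of increasing $s$, is thus an increasing diffeomorphism. It is the identity near the endpoints. For $0\le s\le l$, replace the orbits by
\[
n=(1-\zeta(s/l))\,Y(s,n_0)+\zeta(s/l)\,Y(s,\Pi^{-1}n_0),
\]
where $\zeta$ increases smoothly from $0$ near $0$ to $1$ near $1$. These graphs foliate the same region, and all leaves are now closed. Their curvature is at most $C(1/\e+d/l^2)\le C/\e$. The bending energy has increased by at most $C|G'|/\e\le Cd$. By \eqref{sumd}, the total increase is at most $C\e$.

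We now have a smooth periodic foliation of $\mathcal C$ by layers. Parametrizing its leaves gives a smooth $\psi\in\Aper$ with these level sets. Then $\Psi=F\circ\psi$, where $F$ is Lipschitz, nondecreasing, and $F(t+p)=F(t)+p$. Approximate $F$ in $H^1_{\rm loc}$ by a smooth $\tilde F$ with the same periodicity and $\tilde F'>0$. The phase $\Phi_\e=\tilde F\circ\psi$ has the same layers as $\psi$, and its compression energy is as close as we wish to that of $\Psi$.
\end{proof}

\end{document}
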